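\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Torsion in groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
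We prove an analogue, for groups of diffeomorphisms, of the bound on torsion
given by Selberg's lemma. A group of type $\FP_\infty$ of
$C^2$-diffeomorphisms of a compact connected manifold has finite subgroups of
bounded order, provided that it preserves a probability measure or that the
manifold has nonzero Euler characteristic. As an application, Thompson's group
$T$ has no nontrivial $C^2$-action on a Euclidean space or an even-dimensional
sphere, and its nontrivial $C^2$-actions on compact connected manifolds have no
invariant probability measure.
\end{abstract}
\maketitle

\section{Introduction}
A guiding question in the study of group actions on manifolds is how far groups
of diffeomorphisms behave like linear groups; see the survey \cite{fisher}. One
of the first facts about a finitely generated subgroup of $\GL_n(\C)$ is
Selberg's lemma \cite{selberg}: it is virtually torsion-free. In particular it
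has \emph{bounded torsion}, meaning that there is an upper bound for the orders
of its finite subgroups.

For diffeomorphisms this fails already on the circle. Thompson's group $T$
contains every finite cyclic group, and Ghys and Sergiescu \cite{GS} embedded it
in $\Diff^\infty(S^1)$. Stronger finiteness assumptions do not help here. Recall
that a group $\Gamma$ has \emph{type $\FP_k$} if the trivial module $\Z$ has a
free $\Z\Gamma$-resolution which is finitely generated in degrees at most $k$.
Type $\FP_1$ is finite generation, and a group with a classifying space of
finite $k$-skeleton has type $\FP_k$. The group $T$ has type $\FP_k$ for all $k$
\cite{brown-finiteness}.

In this paper we address the problem of where such groups can act. We show that
they never occur in the setting of the Zimmer program, in which a volume form is
preserved. In fact any invariant probability measure rules them out, however
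small its support.

\begin{theoremalpha}\label{thm:measure}
Let $M$ be a compact connected $n$-manifold and let $\Gamma<\Diff^2(M)$ be a
group of type $\FP_{4n-1}$. If $\Gamma$ preserves a Borel probability measure on
$M$, then $\Gamma$ has bounded torsion.
\end{theoremalpha}

On many manifolds no dynamical hypothesis is needed. We call a manifold
\emph{homologically finite} if its integral homology is finitely generated.

\begin{theoremalpha}\label{thm:euler}
Let $M$ be a connected $n$-manifold. Suppose that $M$ is homologically finite
with $\chi(M)\neq0$, or that $M$ is closed and oriented and has a nonzero
Pontryagin number. Then every subgroup of $\Diff^2(M)$ of type $\FP_{4n-1}$ has
bounded torsion.
\end{theoremalpha}

Both results depend on the following statement, which holds for all groups and
all connected manifolds. It says that a periodic diffeomorphism with a fixed
point is visible in the homology of the Borel construction
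$M_\Gamma=E\Gamma\times_\Gamma M$, in a range of degrees that depends only on
the dimension.

\begin{theoremalpha}\label{thm:fixed}
Let $M$ be a connected $n$-manifold and let $\Gamma<\Diff^2(M)$. If some element
of $\Gamma$ of prime power order $q>2$ has a fixed point, then
$H_i(M_\Gamma;\Z)$ contains an element of order $q$ for some $i\leq4n-1$.
\end{theoremalpha}

Returning to Thompson's group, we obtain restrictions on its actions in all
dimensions at once.

\begin{theoremalpha}\label{thm:thompson}
Suppose that $T$ acts nontrivially by $C^2$-diffeomorphisms on a connected,
homologically finite manifold $M$. Then $\chi(M)=0$, and all elements of
sufficiently large prime order act freely. If $M$ is closed and oriented, its
Pontryagin numbers vanish. If $M$ is compact, no Borel probability measure on
$M$ is invariant.
\end{theoremalpha}

Thus $T$ is a group of smooth diffeomorphisms of the circle which acts only
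trivially, in class $C^2$, on $\R^n$, $D^n$, $S^{2n}$ and $\C P^n$, for every
$n$. The special case of a smooth measure gives a negative answer, in class
$C^2$, to Fisher's question \cite[Problem 11.4]{fisher} of whether $T$ has a
volume-preserving action on a compact manifold. In dimension two the Euler
characteristic is the only obstruction.

\begin{theoremalpha}\label{thm:surfaces}
A compact connected surface admits a nontrivial $C^2$-action of $T$ if and only
if it is an annulus, a M\"obius band, a torus or a Klein bottle.
\end{theoremalpha}

Our methods do not decide whether $T$ acts nontrivially and smoothly on $S^3$.

Before turning to the proofs we comment on the statements and their context.

\subsection{Other bounds on torsion}
Kropholler \cite{kropholler} proved that groups of type $\FP_\infty$ and finite
rational cohomological dimension have bounded torsion. His theorem does not
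apply in our setting, because there is no bound on dimension: Thompson's group
$F$ has type $\FP_\infty$, contains $\Z^k$ for all $k$, and acts faithfully and
smoothly on the closed interval \cite{brown-finiteness,GS}.

There is also a large literature on the structure of individual finite groups
acting on a given compact manifold. Mann and Su \cite{MS} bound the rank of the
elementary abelian ones, and Mundet i Riera \cite{mundet} proves Jordan's
theorem when $\chi(M)\neq0$. Results of this kind cannot bound the order when
$M$ has a circle action. The bounds in Theorems \ref{thm:measure} and
\ref{thm:euler} come from the ambient infinite group and depend on its action.

\subsection{The hypotheses}\label{sec:hypotheses}
Theorem \ref{thm:euler} is false for finitely generated groups. Le Roux and Mann
\cite{LM} show that every countable subset of $\Diff_0^\infty(\R^n)$ lies in a
finitely generated subgroup. So the group $\Q/\Z$ of periodic rotations of the
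plane is contained in a subgroup of $\Diff^\infty(\R^2)$ of type $\FP_1$,
whereas by Theorem \ref{thm:euler} it is contained in none of type $\FP_7$.

Some differentiability is necessary as well. Coning the action of $T$ on the
circle gives a bi-Lipschitz action on the disc which preserves the Dirac mass at
the center. Hence Theorems \ref{thm:measure} and \ref{thm:euler} both fail for
bi-Lipschitz actions.

We do not know whether the two theorems hold in class $C^1$ or for all finitely
presented groups, and we do not claim that the index $4n-1$ is optimal.

\subsection{Relation with other work}
The closest precedent for Theorem \ref{thm:fixed} is due to Bott and Heitsch
\cite{BH}. They used finite cyclic groups of rotations to show that Bott's
vanishing theorem fails over $\Z$, and concluded that the homology of
Haefliger's classifying space is not finitely generated. We apply their
mechanism to the Borel construction of a single action, whose homology
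\emph{is} finitely generated, and read the conclusion as a restriction on the
rotations. Finite cyclic subgroups are used to detect powers of the Euler class
of flat circle bundles in \cite{nariman,KMM}. Bustamante, Jim\'enez Rolland and
Morales \cite[Lemma 5.1 and Theorem 6.1]{BJM} detect powers of the Euler class
at a fixed point of a surface in this way, and combine this with Bott's theorem.
Our Lemma \ref{lem:cyclic} is a version of their lemma in arbitrary dimension.

Periodic maps without fixed points need a different argument. Hirsch and
Thurston \cite{HT} showed that an invariant measure makes the real cohomology of
the base of a flat bundle inject into that of the total space. Maruyama
\cite{maruyama} has recently used averaging to show that the real Pontryagin
classes of volume-preserving flat sphere bundles vanish. Real coefficients say
nothing about finite groups, so in Proposition \ref{prop:measure} we use the
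finiteness hypothesis to make the averaging integral. The way in which we then
bound the order of a finite group is in the spirit of Browder \cite{browder} and
Gottlieb \cite{gottlieb}.

Finally, actions of the full group $\Diff_0^\infty(S^1)$ on compact manifolds
are governed by the continuity and structure theorems of Hurtado \cite{hurtado}
and Chen--Mann \cite{CM}. These do not apply to countable subgroups such as $T$.

\subsection{Notation}
From now on $M$ is a connected, second countable, smooth manifold of dimension
$n\geq1$, possibly with boundary and possibly nonorientable. We write
$\Diff^r(M)$ for its group of $C^r$-diffeomorphisms. All groups are discrete.
Homology and cohomology have integer coefficients unless others are displayed,
and $C_*(M)$ is the singular chain complex.

\subsection{Organization of the paper}
Section \ref{sec:background} collects standard material. In Section
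\ref{sec:transfer} we construct transfers from an invariant measure, from the
Euler characteristic and from Pontryagin numbers. Theorem \ref{thm:fixed} is
proved in Section \ref{sec:fixed}, and Theorems \ref{thm:measure} and
\ref{thm:euler} in Section \ref{sec:bounded}. Section \ref{sec:thompson}
contains the applications to Thompson's group. In Appendix \ref{sec:bott} we
recall the proof of Bott's theorem in the regularity that we need.

\section{Background}\label{sec:background}

\subsection{The Borel construction}
An action of $\Gamma$ on $M$ determines a bundle
\[
M\longrightarrow M_\Gamma\xrightarrow{\ \pi\ }B\Gamma .
\]

\begin{lem}\label{lem:fg}
If $\Gamma$ has type $\FP_k$ and $M$ is homologically finite, then
$H_i(M_\Gamma)$ is finitely generated for $i\leq k$.
\end{lem}
\begin{proof}
Let $F_*\to\Z$ be a free resolution, finitely generated in degrees at most $k$.
For $a\leq k$ the group $H_a(\Gamma;H_b(M))$ is a subquotient of
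$F_a\otimes_\Gamma H_b(M)$, which is a finite sum of copies of $H_b(M)$. The
claim follows from the Serre spectral sequence of $\pi$.
\end{proof}

We will often use the following \emph{lifting property}
\cite[Chapter I, \S8]{brown-book}. If $F_*$ is a nonnegative complex of
projective modules and $X\to Y$ is a quasi-isomorphism, then every chain map
$F_*\to Y$ lifts to $X$ up to chain homotopy.

\subsection{Finite groups with a fixed point}

\begin{lem}\label{lem:linear}
Let $G<\Diff^1(M)$ be a finite group fixing a point $x$. Then the derivative
$G\to\GL(T_xM)$ is injective. If moreover the exponent of $G$ divides an integer
$m\geq2$, then $|G|\leq b(n,m)$ for an integer $b(n,m)$ depending only on $n$
and $m$.
\end{lem}
\begin{proof}
Let $g$ have finite order $q$, and let $Y$ be the closed set of fixed points of
$g$ at which its derivative is the identity. Given $y\in Y$ and a chart $\psi$
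around $y$, the map $\varphi=\frac1q\sum_{i=0}^{q-1}\psi\circ g^i$ is defined
near $y$ and has the same derivative at $y$ as $\psi$. So $\varphi$ is injective
near $y$. Since $\varphi\circ g=\varphi$, the map $g$ is the identity near $y$.
Thus $Y$ is open, and $g=\id$ whenever $Y$ is nonempty.

We may therefore regard $G$ as a subgroup of $\mathrm O(n)$. If $g\neq h$ are in
$G$, then $h^{-1}g$ has a nontrivial $m$-th root of unity as an eigenvalue, so
$\|g-h\|\geq|e^{2\pi i/m}-1|$ in the operator norm. Compactness of
$\mathrm O(n)$ gives the bound.
\end{proof}

\subsection{Pontryagin classes of an action}
A $C^1$-action of $\Gamma$ on $M$ defines the vector bundle
$\nu=E\Gamma\times_\Gamma TM$ over $M_\Gamma$. We denote its integral Pontryagin
classes by
\[
p_j=(-1)^jc_{2j}(\nu\otimes\C)\in H^{4j}(M_\Gamma).
\]
The second derivative is used only through the next result; see Appendix
\ref{sec:bott}.

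\begin{thm}[Bott \cite{bott}]\label{thm:bott}
If the action is by $C^2$-diffeomorphisms, then every monomial in the classes
$p_j$ of cohomological degree $k>2n$ evaluates to zero on $H_k(M_\Gamma)$.
\end{thm}

\subsection{Thompson's group}\label{sec:T}
The group $T$ consists of the orientation-preserving piecewise linear
homeomorphisms of $\R/\Z$ which preserve the set of dyadic points, have dyadic
breakpoints, and have slopes that are powers of $2$. It is simple \cite{CFP}, it
has type $\FP_k$ for every $k$ \cite{brown-finiteness}, and it is conjugate to a
group of $C^\infty$-diffeomorphisms of the circle \cite{GS}. It contains an
element of each order $m$: cut the circle into $m$ intervals of the form
$[a2^{-l},(a+1)2^{-l}]$ and permute them cyclically by affine maps.

\section{Three constructions of a transfer}\label{sec:transfer}
Let a finite group $G$ act on $M$ by homeomorphisms. We say that an integer $d$
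is a \emph{transfer degree} for $G$ if, for every $\Z G$-module $A$, the kernel
of
\[
\pi^*:H^*(BG;A)\longrightarrow H^*(M_G;A)
\]
is annihilated by $d$. The order of $G$ is always a transfer degree. Our aim is
to find a nonzero one that serves for all finite subgroups of an infinite group.

Let $\Gamma$ act on $M$ by homeomorphisms and let $F_*\to\Z$ be a free
$\Z\Gamma$-resolution. An equivariant chain map $\tau:F_*\to C_*(M)$ induces a
map $\Z=H_0(F_*)\to H_0(M)=\Z$. This is multiplication by an integer, which we
call the \emph{degree} of $\tau$.

\begin{lem}\label{lem:degree}
The degree of $\tau$ is a transfer degree for every finite subgroup $G<\Gamma$.
\end{lem}
\begin{proof}
Let $d$ be the degree. The complex $F_*$ is also a free $\Z G$-resolution, and
the projection $C_*(EG\times M)\to C_*(M)$ is a quasi-isomorphism. So $\tau$
lifts up to homotopy to a $G$-chain map $\tau':F_*\to C_*(EG\times M)$. The
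composite of $\tau'$ with the projection to $C_*(EG)$ is a map of free
resolutions lying over multiplication by $d$. Applying $\Hom_G(-,A)$, we find
that $(\tau')^*\pi^*$ is multiplication by $d$ on $H^*(G;A)$.
\end{proof}

\subsection{The transfer via an invariant measure}
Let $\mathcal C_k(M)$ be the vector space of compactly supported finite signed
Borel measures on the space of singular $k$-simplices of $M$, with its
compact-open topology. The face maps make $\mathcal C_*(M)$ a chain complex, and
sending a simplex to its Dirac mass defines a natural chain map
\begin{equation}\label{eq:dirac}
C_*(M)\otimes\R\longrightarrow\mathcal C_*(M).
\end{equation}
Hansen \cite{hansen} and Zastrow \cite{zastrow} proved that this map is a
quasi-isomorphism for CW-complexes, and so for compact smooth manifolds.

\begin{prop}\label{prop:measure}
Let $M$ be compact and let $\Gamma$ be a group of type $\FP_{n+1}$ acting on $M$
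by homeomorphisms that preserve a Borel probability measure $\mu$. Then some
integer $d\neq0$ is a transfer degree for all finite subgroups of $\Gamma$.
\end{prop}
\begin{proof}
Choose $F_*$ with $F_0,\dots,F_{n+1}$ finitely generated. The measure $\mu$ is
an invariant $0$-cycle of $\mathcal C_*(M)$, so it defines an equivariant chain
map $F_*\to\Z\to\mathcal C_*(M)$. Lifting through \eqref{eq:dirac} gives an
equivariant chain map
\[
\sigma:F_*\longrightarrow C_*(M)\otimes\R .
\]
Total mass vanishes on boundaries and $\mu$ has mass one. Hence $\sigma$ sends
$1\in H_0(F_*)$ to $1\in H_0(M;\R)$.

To pass to integer coefficients we truncate. Let $D_i=C_i(M)$ for $i<n$, let
$D_n=C_n(M)/\partial C_{n+1}(M)$, and let $D_i=0$ for $i>n$. As $M$ has no
homology above degree $n$, the quotient map $C_*(M)\to D_*$ is an equivariant
quasi-isomorphism. For $R=\Z$ or $\R$, the equivariant chain maps
$F_*\to D_*\otimes R$ form the kernel $K_R$ of
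\[
\delta_R:\bigoplus_{i=0}^n\Hom_\Gamma(F_i,D_i\otimes R)\longrightarrow
\bigoplus_{i=0}^n\Hom_\Gamma(F_{i+1},D_i\otimes R),
\qquad (f_i)\longmapsto(f_i\partial-\partial f_{i+1}),
\]
where $f_{n+1}=0$. The modules $F_i$ that appear are finitely generated and
free, so $\delta_\R=\delta_\Z\otimes\R$. Since $\R$ is flat over $\Z$, it
follows that $K_\R=K_\Z\otimes\R$.

The effect on $H_0$ defines homomorphisms $\deg_R:K_R\to R$ with
$\deg_\R=\deg_\Z\otimes\R$. The image of $\sigma$ in $K_\R$ has degree one.
Therefore $\deg_\Z\neq0$, and there is an equivariant chain map $F_*\to D_*$ of
some degree $d\neq0$. Lift it to $C_*(M)$ and apply Lemma \ref{lem:degree}.
\end{proof}

\subsection{The transfer via the Euler characteristic}
The next construction is the transfer of Becker and Gottlieb \cite{BG}, in the
form given by Dold and Puppe \cite{DP}. We include it because $M$ need not be
compact.

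\begin{prop}\label{prop:euler}
If $M$ is homologically finite, then $\chi(M)$ is a transfer degree for every
finite group $G$ of homeomorphisms of $M$.
\end{prop}
\begin{proof}
Write $C=C_*(M)$ and $C^\vee=\Hom(C,\Z)$. As a complex of abelian groups, $C$ is
homotopy equivalent to a bounded complex $C'$ of finitely generated free abelian
groups. For any complex $X$, the natural map
\[
\theta_X:X\otimes C^\vee\longrightarrow\Hom(C,X)
\]
is therefore a quasi-isomorphism, since its analogue for $C'$ is an isomorphism.
Let $\tr:C\otimes C^\vee\to\Z$ be the evaluation map, with the Koszul sign. The
homomorphism
\[
\tr\circ\,\theta_C^{-1}:H_0\Hom(C,C)\longrightarrow\Z
\]
can be computed with $C'$ in place of $C$, where it is the alternating sum of
traces. So it sends the identity to $\chi(M)$.

The Alexander--Whitney diagonal $\Delta$ is natural, and hence is a
$G$-invariant $0$-cycle in $\Hom(C,C\otimes C)$. Let $F_*$ be a free
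$\Z G$-resolution of $\Z$. Lifting the resulting map
$F_*\to\Z\to\Hom(C,C\otimes C)$ through the equivariant map
$\theta_{C\otimes C}$ gives $\sigma:F_*\to C\otimes C\otimes C^\vee$. Put
$\tau=(1\otimes\tr)\sigma$. If $\varepsilon:C\to\Z$ is the augmentation, then
$\varepsilon\tau=\tr\circ(\varepsilon\otimes1\otimes1)\sigma$ and
$(\varepsilon\otimes1)\Delta=\id_C$. By the naturality of $\theta$, the degree
of $\tau$ is $\chi(M)$, and Lemma \ref{lem:degree} applies.
\end{proof}

\subsection{The transfer via Pontryagin numbers}

\begin{prop}\label{prop:pontryagin}
If $M$ is closed and oriented, then each Pontryagin number of $M$ is a transfer
degree for every finite group $G$ of orientation-preserving
$C^1$-diffeomorphisms of $M$.
\end{prop}
\begin{proof}
Let $P\in H^n(M_G)$ be a monomial in the classes $p_j$, and let $d$ be its value
on the fiber $M$. Integration along the fiber
$\pi_!:H^{k+n}(M_G;A)\to H^k(BG;A)$ satisfies
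$\pi_!(\pi^*\xi\smile P)=d\,\xi$. So $\pi^*\xi=0$ implies $d\,\xi=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:fixed}}\label{sec:fixed}
We begin with the linear case. In dimension two, where $p_1$ is the square of
the Euler class, compare \cite[Lemma 5.1]{BJM}.

\begin{lem}\label{lem:cyclic}
Let $G$ be cyclic of order $q>2$, a power of the prime $p$, and let $V$ be a
faithful real representation of $G$ of dimension $n$. Then there is a $j$ with
$1\leq j\leq n/2$ such that $p_j(V)^k\in H^{4jk}(BG)$ has order $q$ for all
$k\geq1$.
\end{lem}
\begin{proof}
Let $L$ be a faithful complex character of $G$ and put $u=c_1(L)$, so that
$H^*(BG)=\Z[u]/(qu)$. The representation $V\otimes\C$ is a sum of $r\leq n/2$
pairs $L^{w_i}\oplus L^{-w_i}$, some trivial characters, and, if $p=2$, some
copies of $L^{q/2}$. In the last case $q/2$ is even, because $q>2$.

The subgroup of order $p$ acts trivially on $L^w$ whenever $p$ divides $w$. As
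$V$ is faithful, the number $j$ of indices $i$ with $p\nmid w_i$ is positive.
Under the ring homomorphism $\Z[u]/(qu)\to\F_p[u]$, the total Chern class of
$V\otimes\C$ goes to
\[
\prod_{p\,\nmid\,w_i}(1-w_i^2u^2),
\]
which has degree exactly $2j$ in $u$. Hence $p_j(V)=c\,u^{2j}$ with $c$ prime to
$p$, and $p_j(V)^k$ generates $H^{4jk}(BG)\cong\Z/q$.
\end{proof}

Theorem \ref{thm:fixed} is contained in the following more precise statement.

\begin{thm}\label{thm:fixed-body}
Let $\Gamma<\Diff^2(M)$, and let $G<\Gamma$ be a cyclic group of prime power
order $q>2$ fixing a point $x$. Let $\iota:BG=E\Gamma/G\to M_\Gamma$ be the map
$[e]\mapsto[e,x]$. Then for some odd $i\leq4n-1$ the homomorphism
\[
\iota_*:\Z/q\cong H_i(BG)\longrightarrow H_i(M_\Gamma)
\]
is injective.
\end{thm}
\begin{proof}
The bundle $\iota^*\nu$ is associated with the representation $T_xM$, which is
faithful by Lemma \ref{lem:linear}. Take $j$ as in Lemma \ref{lem:cyclic}, and
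let $k$ be the least integer with $4jk>2n$. Then $4jk\leq2n+4j\leq4n$. Put
$i=4jk-1$ and $P=p_j^k\in H^{i+1}(M_\Gamma)$. The class $\iota^*P$ has order
$q$.

By Theorem \ref{thm:bott}, $P$ vanishes on $H_{i+1}(M_\Gamma)$. The universal
coefficient theorem then places $P$ in the subgroup $\Ext(H_i(M_\Gamma),\Z)$ of
$H^{i+1}(M_\Gamma)$. On this subgroup $\iota^*$ is induced by $\iota_*$, so it
factors through $\Ext(J,\Z)$, where $J$ is the image of $\iota_*$ in degree $i$.
It follows that $|J|$ annihilates $\iota^*P$. Therefore $|J|=q$.
\end{proof}

\begin{cor}\label{cor:stabilizers}
Let $M$ be homologically finite and let $\Gamma<\Diff^2(M)$ have type
$\FP_{4n-1}$. There is an integer $s\geq1$ such that every finite subgroup of
$\Gamma$ with a fixed point has order dividing $s$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:fg}, the torsion subgroup of
$\bigoplus_{i\leq4n-1}H_i(M_\Gamma)$ is finite, say of order $t$. Let
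$G<\Gamma$ be a finite group with a fixed point. By Theorem
\ref{thm:fixed-body}, each element of $G$ of prime power order has order
dividing $2t$. So the exponent of $G$ divides $2t$, and by Lemma
\ref{lem:linear} we may take $s=b(n,2t)!$.
\end{proof}

\begin{rmk}
When $M=\R^n$ we have $M_\Gamma\simeq B\Gamma$, and elements of prime power
order have fixed points by Smith theory. Hence if any group $\Gamma$ of
$C^2$-diffeomorphisms of $\R^n$ has an element of prime power order $q>2$, then
so does $H_i(\Gamma;\Z)$ for some $i\leq4n-1$.
\end{rmk}

\section{Proofs of Theorems \ref{thm:measure} and \ref{thm:euler}}
\label{sec:bounded}
It remains to pass from point stabilizers to arbitrary finite subgroups. This is
where the transfers of Section \ref{sec:transfer} are used. The argument is the
cup-length estimate of Lusternik--Schnirelmann theory, applied to the class
studied by Berstein \cite{berstein}.

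\begin{lem}\label{lem:order}
Let a finite group $G$ act on $M$ by homeomorphisms. Suppose that the order of
every point stabilizer divides $s$, and that $d$ is a transfer degree for $G$.
Then $|G|$ divides $d\,s^{n+1}$.
\end{lem}
\begin{proof}
Let $I$ be the augmentation ideal of $\Z G$, and let $\beta\in H^1(G;I)$ be the
class of the extension $0\to I\to\Z G\to\Z\to0$. In the exact sequences
\[
0\longrightarrow I^{\otimes(k+1)}\longrightarrow\Z G\otimes I^{\otimes k}
\longrightarrow I^{\otimes k}\longrightarrow0
\]
the middle terms are free. Their connecting maps, which are cup product with
$\beta$, are thus isomorphisms in Tate cohomology. Consequently
$\beta^{n+1}\in H^{n+1}(G;I^{\otimes(n+1)})$ corresponds to the generator of
$\widehat H^0(G;\Z)=\Z/|G|$, and has order $|G|$. By the definition of a
transfer degree, it suffices to prove that
\begin{equation}\label{eq:vanish}
\pi^*(s\beta)^{n+1}=0 .
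\end{equation}

Each $x\in M$ has a $G_x$-invariant open neighborhood $S_x$ which is disjoint
from $gS_x$ for $g\notin G_x$. The orbit space $M/G$ is separable and
metrizable, and we claim that its covering dimension is at most $n$. Indeed, the
set of points with a given stabilizer is locally closed in $M$. If $x$ belongs
to this set, the orbit map is injective on its intersection with $S_x$. So $M/G$
is a countable union of compact sets homeomorphic to subsets of $M$, and the
claim follows from the countable sum theorem \cite[\S1.5]{engelking}.

The cover of $M/G$ by the images of the sets $S_x$ therefore has a locally
finite open refinement whose nerve has dimension at most $n$. Map $M/G$ to this
nerve by a partition of unity, and pull back the open stars of the vertices of
its barycentric subdivision. Grouping the vertices by the dimension of the
corresponding simplex gives a refinement made of $n+1$ families of pairwise
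disjoint open sets. Taking preimages in $M$, we obtain
\[
M=U_0\cup\dots\cup U_n,
\]
where each $U_a$ is a disjoint union of invariant open sets $W$, and each $W$
lies in some $G\cdot S_x$.

Such a set $W$ maps equivariantly to $G/G_x$, so the projection $W_G\to BG$
factors through $BG_x$. Since $s$ annihilates $H^1(G_x;I)$, the class
$\pi^*(s\beta)$ vanishes on $W_G$, and hence on $(U_a)_G$. It therefore lifts to
$H^1(M_G,(U_a)_G;I)$ for each $a$. The product of these $n+1$ lifts lies in the
cohomology of the pair $(M_G,M_G)$, which is zero. This proves
\eqref{eq:vanish}.
\end{proof}

We now prove Theorems \ref{thm:measure} and \ref{thm:euler}, which we restate
together.

\begin{thm}\label{thm:bounded}
Let $M$ be homologically finite and let $\Gamma<\Diff^2(M)$ have type
$\FP_{4n-1}$. Then $\Gamma$ has bounded torsion in each of the following cases:
\begin{enumerate}
\item $M$ is compact and $\Gamma$ preserves a Borel probability measure;
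\item $\chi(M)\neq0$;
\item $M$ is closed and oriented, and has a nonzero Pontryagin number.
\end{enumerate}
\end{thm}
\begin{proof}
Take $s$ as in Corollary \ref{cor:stabilizers}. In case (1), note that
$n+1\leq4n-1$ and take $d$ as in Proposition \ref{prop:measure}. In case (2) let
$d=\chi(M)$, and in case (3) let $d$ be a nonzero Pontryagin number. In all
cases $d\neq0$.

Let $G<\Gamma$ be finite. In case (3) let $G'$ be its orientation-preserving
subgroup, and otherwise let $G'=G$. By Propositions \ref{prop:measure},
\ref{prop:euler} and \ref{prop:pontryagin}, $d$ is a transfer degree for $G'$.
The point stabilizers of $G'$ have order dividing $s$. Lemma \ref{lem:order}
shows that $|G'|$ divides $d\,s^{n+1}$. So $|G|$ divides $2d\,s^{n+1}$, which
does not depend on $G$.
\end{proof}

\begin{rmk}
Proposition \ref{prop:measure} and Lemma \ref{lem:order} use no
differentiability. Taking $s=1$, they show that in a group of type $\FP_{n+1}$
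of measure-preserving homeomorphisms of a compact $n$-manifold, the finite
subgroups that act freely have bounded order.
\end{rmk}

\section{Smooth actions of Thompson's group}\label{sec:thompson}
We first prove Theorem \ref{thm:thompson}, in the following form.

\begin{thm}\label{thm:thompson-body}
Let $M$ be homologically finite and let $\rho:T\to\Diff^2(M)$ be a nontrivial
homomorphism. Then none of the conditions \textup{(1)--(3)} of Theorem
\ref{thm:bounded} holds for $\Gamma=\rho(T)$. Moreover, for all but finitely
many primes $p$, every subgroup of order $p$ acts freely.
\end{thm}
\begin{proof}
Since $T$ is simple, $\rho$ is injective. By Section \ref{sec:T}, the group
$\rho(T)$ has type $\FP_{4n-1}$ and does not have bounded torsion. The first
assertion now follows from Theorem \ref{thm:bounded}. The second holds for every
prime that does not divide the integer $s$ of Corollary \ref{cor:stabilizers}.
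\end{proof}

\begin{rmk}
Connectedness is irrelevant for Fisher's question. Having no nontrivial finite
quotients, $T$ preserves each component of a compact manifold. A nontrivial
volume-preserving action would thus restrict to a nontrivial volume-preserving
action on some component.
\end{rmk}

The surfaces listed in Theorem \ref{thm:surfaces} are the compact connected
surfaces of Euler characteristic zero. So that theorem follows from Theorem
\ref{thm:thompson-body} and the next construction.

\begin{prop}\label{prop:surfaces}
The group $T$ acts faithfully by $C^\infty$-diffeomorphisms on the annulus, the
torus, the M\"obius band and the Klein bottle.
\end{prop}
\begin{proof}
Fix the Ghys--Sergiescu action on $\R/\Z$. Its products with the trivial actions
on an interval and on a circle settle the first two cases.

For the others, consider the open cylinder $N=\R^2/\Z(1,1)$. If $\tilde g$ is a
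lift to $\R$ of $g\in T$, the diffeomorphism
$(x,y)\mapsto(\tilde gx,\tilde gy)$ of $N$ does not depend on the lift. This
defines a smooth action of $T$ on $N$ which commutes with the involutions
\[
\alpha(x,y)=(y+1,x),\qquad \alpha'(x,y)=(y,x+1).
\]
In the coordinates $v=(x+y)/2\in\R/\Z$ and $w=x-y\in\R$, these are
\[
\alpha(v,w)=(v+\tfrac12,\,1-w),\qquad \alpha'(v,w)=(v+\tfrac12,\,-1-w).
\]
They generate an infinite dihedral group acting freely and properly on $N$, and
the quotient is a Klein bottle. The annulus $0\leq w\leq1$ is invariant under
$T$ and $\alpha$, and its quotient by $\alpha$ is a M\"obius band. The circle
$w=0$ embeds in both quotients and carries the original action, so both actions
are faithful.
\end{proof}

\begin{rmk}
Mann and Tshishiku \cite[Problem 1.4]{MT} ask when an action on the boundary of
a manifold extends to the manifold. By Theorem \ref{thm:surfaces} and the proof
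above, the M\"obius band is the only compact connected surface bounded by one
circle over which the Ghys--Sergiescu action extends in class $C^2$. Bott's
theorem was used to obstruct extensions over the disc by Bowden \cite{bowden}.
\end{rmk}

\appendix
\section{Bott's theorem for $C^2$-actions}\label{sec:bott}
Theorem \ref{thm:bott} is classical, but it is often proved only for smooth
foliations. We recall Bott's argument here and explain why two derivatives are
enough.

\subsection{Tame forms and connections}
Call a differential form on a manifold without boundary \emph{tame} if both it
and its distributional exterior derivative are continuous. By mollification,
this means that it is locally a uniform limit of smooth forms whose exterior
derivatives also converge uniformly. It follows that tame forms include the
$C^1$-functions, are closed under wedge products, exterior derivatives and
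pullback by $C^1$-maps, and satisfy the Poincar\'e lemma. They form a fine
resolution of the constant sheaf $\R$, so the inclusion of smooth forms into
tame forms is a quasi-isomorphism.

A connection on a $C^1$ vector bundle is \emph{tame} if its connection matrices
in $C^1$-frames are tame. This does not depend on the frame, because a change of
frame $h$ replaces $\omega$ by $h^{-1}\omega h+h^{-1}dh$. The transgression
formula of Chern--Weil theory is an algebraic identity, so it applies to a tame
connection and a smooth one, for any compatible smooth structures. Hence the
Pontryagin forms of a tame connection represent the real Pontryagin classes.

\subsection{Proof of Theorem \ref{thm:bott}}
We may replace $M$ by its interior. A homology class of $M_\Gamma$ is supported
over a finite subcomplex of $B\Gamma$, and such a complex is homotopy equivalent
to an open subset $B$ of a Euclidean space. It is therefore enough to consider a
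principal $\Gamma$-covering $\widetilde B\to B$ and the $C^2$-manifold
$E=\widetilde B\times_\Gamma M$, and to show that the Pontryagin monomials of
its vertical tangent bundle $\nu$ vanish in $H^k(E;\R)$ for $k>2n$.

Choose a locally finite cover of $B$ by open sets $B_a$ over which the covering
is trivial, and a smooth partition of unity $(\lambda_a)$ subordinate to it. The
trivializations give projections $f_a:E|_{B_a}\to M$ and $C^1$-isomorphisms
$\nu\cong f_a^*TM$. On overlaps, two of these projections differ locally by an
element of $\Gamma$. Fix a smooth connection $\nabla$ on $TM$, and define a tame
connection on $\nu$ by
\[
\nabla'=\sum_a\lambda_a\,f_a^*\nabla .
\]
Work near a point of $E$ with one of the projections $f$, and with a frame
pulled back from $M$ by $f$. Each $f_a^*\nabla$ is then the pullback by $f$ of a
connection $\gamma^*\nabla$ with $\gamma\in\Gamma$, which is tame because
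$\gamma$ is $C^2$. So the matrix of $\nabla'$ is
$\omega=\sum_a\lambda_a\omega_a$, where each $\omega_a$ is pulled back from $M$.
Its curvature is
\[
\sum_a d\lambda_a\wedge\omega_a+\sum_a\lambda_a\,d\omega_a+\omega\wedge\omega .
\]
Every term has a factor of positive degree pulled back from the $n$-manifold
$M$, so any product of more than $n$ entries of this matrix is zero. A
Pontryagin form of degree $k$ is a homogeneous polynomial of degree $k/2$ in
these entries. It therefore vanishes when $k>2n$. \qed

\end{document}
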